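\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\gon}{\operatorname{gon}}
\newcommand{\full}{\mathrm{full}}
\newcommand{\simp}{\mathrm{simp}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[proposition]{Example}

\title{Points on curves of fixed gonality over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wood's conjecture on the number of points on a random degree $n$ cover of a curve over $\F_q$, for every $n$ and every base curve, when the characteristic exceeds $n$ and $q$ exceeds a bound depending only on $n$. The fibers over distinct places are asymptotically independent, and the error term saves a power and is uniform in the base curve. As applications, we obtain an asymptotic formula for the number of curves of genus $g$ and gonality $n$, find the limiting distribution of their numbers of points, and answer Wood's question about tetragonal curves with dihedral monodromy.
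\end{abstract}
\maketitle

\section{Introduction}

How many rational points does a random curve over $\F_q$ have, when $q$ is fixed and the genus is large? For hyperelliptic curves the average is $q+1$ \cite{KR}. For trigonal curves it is $q+2-\frac{1}{q^2+q+1}$ \cite{Wood}. Erman and Wood \cite{EW} found the trigonal distribution again by applying their semiample Bertini theorem to curves of bidegree $(3,d)$ in a Hirzebruch surface. In all of these results, the fibers of the map to $\P^1$ behave independently.

Now take curves with a map of degree $n\geq4$ to $\P^1$. The sieve of \cite{EW} still applies to curves of bidegree $(n,d)$, but these curves have only about $\frac{n+1}{n-1}g$ moduli, while $n$-gonal curves have $2g+2n-5$. So the sieve misses almost all of the family. Wood \cite[\S3]{Wood} conjectured an answer for the whole family, over any base curve, from the local masses of Bhargava \cite{Bha}.

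To state it, suppose that $\operatorname{char}\F_q>n$. Choose an \'etale algebra $L$ of degree $n$ over $\F_q((t))$ with probability proportional to $q^{-c(L)}/\#\Aut L$, where $c(L)$ is the valuation of the discriminant. Let $X_n$ be the number of factors of $L$ with residue field $\F_q$. Let $p(n,j)$ be the number of partitions of $n$ into $j$ parts, and put
\[
m_n=\sum_{k=0}^{n-1}p(n,n-k)q^{-k},\qquad m_0=1.
\]
A degree $n$ cover is \emph{full} if its geometric monodromy group is $S_n$.

\begin{theorem}[Wood's conjecture for large $q$]\label{T:wood}
For each $n\geq2$ there is a $q_0(n)$ with the following property. Let $q\geq q_0(n)$ have characteristic greater than $n$, and let $E$ be any curve over $\F_q$. Let $\pi\colon C\to E$ be a uniformly random full cover of degree $n$ and genus $g$. As $g\to\infty$, the numbers $\#\pi^{-1}(z)(\F_q)$, for $z\in E(\F_q)$, converge in distribution to independent copies of $X_n$. In particular, the average number of points in each of these fibers tends to
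\[
\frac1{m_n}\sum_{e=1}^n q^{1-e}m_{n-e}.
\]
\end{theorem}

\paragraph{{\bf 1.}} The last assertion is the conjecture as Wood states it; see Example~\ref{E:law}. She makes it for every $q$ of characteristic greater than $n$. We do not reach that range, since our proof needs $q\geq q_0(n)$. The bound does not depend on $E$, and the genus grows with $q$ held fixed.

\smallskip
\paragraph{{\bf 2.}} The case $n=3$ is proved in \cite{Wood} using \cite{DW}, and the counting theorems of \cite{BSW} treat $n\leq5$. These results need no lower bound on $q$. They rest on parametrizations that are special to low degree.

\smallskip
\paragraph{{\bf 3.}} Theorem~\ref{T:local} below prescribes the completion of the cover at any finite set $S$ of places. It gives an asymptotic formula even when $\deg S$ and the genus of $E$ are as large as a small multiple of the degree of the discriminant.

\medskip

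Uniformity in $E$ lets us remove the condition on the monodromy, and then pass from covers to points of the moduli space of curves. Gonality will always mean gonality over $\F_q$.

\begin{theorem}[Curves of fixed gonality]\label{T:gonality}
Let $n\geq2$, and let $q\geq q_0(n)$ have characteristic greater than $n$. Give each curve $C$ over $\F_q$ the weight $1/\#\Aut C$. There are $\gamma_n,\delta>0$ such that the curves of genus $g$ and gonality $n$ have total weight
\[
\gamma_nq^{2g}+O(q^{(2-\delta)g}).
\]
On these curves, $\#C(\F_q)$ has a limiting distribution as $g\to\infty$. If $n$ is prime, it is that of a sum of $q+1$ independent copies of $X_n$. In general it is the mixture of such sums described in \S\ref{S:gonality}.
\end{theorem}

Wood \cite[\S3]{Wood} also asked for the distribution of points on tetragonal curves with monodromy $D_4$. We find it in Example~\ref{E:D4}. In that family the fibers are \emph{not} independent.

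Our method goes back to Ellenberg, Venkatesh and Westerland \cite{EVW}, and the essential input is the theorem of Landesman and Levy \cite{LL1} on the stable homology of Hurwitz spaces of a disc. In \cite{LL2}, Landesman and Levy extend their theorem to punctured surfaces and count $S_n$-extensions of $\F_q(t)$. Santens \cite{San} determines the leading constant in Malle's conjecture over $\F_q(t)$, and Ma \cite{Ma} studies stability slopes and secondary terms there. We claim no novelty for the total count of full covers of $\P^1$. What we add is the joint distribution at several places over an arbitrary base, its uniformity, and the consequences for all covers and for gonality.

The proof treats every prescribed place, and every place of non-simple branching, as a puncture of the base. The covers that are simply branched elsewhere are the points of a finite \'etale cover of a configuration space. We show that this cover has the same low-degree homology as the configuration space, in a range that depends on neither the genus nor the number of punctures. That statement, Theorem~\ref{T:top}, is of the kind proved in \cite{LL2}, and the credit for it belongs there. Because all of our sums depend on its uniformity, we derive the exact form that we need from the case of a disc.

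\subsection{Outline of paper}
\S\ref{S:notation} fixes notation. \S\ref{S:main} states Theorem~\ref{T:local} and three lemmas, and deduces Theorems~\ref{T:local} and~\ref{T:wood} from the lemmas. \S\ref{S:examples} gives examples. \S\ref{S:lemmas} contains the topology, and \S\ref{S:branch} proves the three lemmas. \S\ref{S:further} treats arbitrary monodromy and proves Theorem~\ref{T:gonality}.

\section{Notation}\label{S:notation}

Fix $n\geq2$ and assume that $\operatorname{char}\F_q>n$, so that all covers of degree at most $n$ are separable and tame. Curves are smooth, projective and geometrically connected, and a \emph{cover} is a finite map of curves. Let $E$ have genus $h$ and function field $K$. The discriminant of a degree $n$ cover $C\to E$ has the even degree
\[
b(C/E)=2g_C-2-n(2h-2).
\]
Unless we say otherwise, covers are counted with weight $1/\#\Aut(C/E)$. On full covers of a given degree this weight is constant. A geometric branch point is \emph{simple} if its inertia is a transposition.

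For a place $v$ of $E$, put $|v|=q^{\deg v}$. \'Etale $K_v$-algebras $L$ of degree $n$ correspond to conjugacy classes of pairs $x,y\in S_n$ with $xyx^{-1}=y^{|v|}$, and $c(L)$ is $n$ minus the number of cycles of $y$. Since $y^{|v|}$ is conjugate to $y$, the choices of $x$ form a coset of the centralizer of $y$. This gives Bhargava's mass formula
\begin{equation}\label{E:mass}
\sum_{c(L)=k}\frac1{\#\Aut L}=p(n,n-k).
\end{equation}
Define
\[
M_v(u)=\sum_{k=0}^{n-1}p(n,n-k)u^{k\deg v},\qquad
\mu_v(L)=\frac{|v|^{-c(L)}}{M_v(1/q)\,\#\Aut L},
\]
so that $\mu_v$ is a probability measure, and set
\[
\kappa_n(E)=\frac{q^{1-h}\,\#\Pic^0(E)}{q-1}\prod_v\left(1-|v|^{-1}\right)M_v(1/q).
\]
For a finite set $S$ of places and a tuple $L=(L_v)_{v\in S}$, write $\deg S=\sum\deg v$, $c(L)=\sum c(L_v)\deg v$ and $\Aut L=\prod\Aut L_v$.

The letter $A$ denotes a constant depending only on $n$, and \emph{not} on $q$ or $E$. We enlarge it finitely many times, and we choose $q_0(n)$ large in terms of $A$. Constants in the $O$ notation may depend on $n$ and $q$. By the Riemann hypothesis for $E$, the number of effective divisors of degree $d$ on $E$ is at most $2\cdot4^hq^d$.

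We write $\Conf_r$ for the space of unordered configurations of $r$ distinct points. Homology has rational coefficients.

\section{Main theorem}\label{S:main}

Let $N(b;S,L)$ count the full degree $n$ covers $C\to E$ with $b(C/E)=b$ and $\F_q(C)\otimes_KK_v\cong L_v$ for all $v\in S$.

\begin{theorem}[Covers with local conditions]\label{T:local}
There is a $\delta\in(0,\frac14]$, depending only on $n$, such that for $q\geq q_0(n)$, for all $E$, $S$ and $L$, and for every even integer $b$,
\[
N(b;S,L)=\kappa_n(E)\,q^b\prod_{v\in S}\mu_v(L_v)+O\left(A^{h+\deg S}q^{(1-\delta)b}\right).
\]
\end{theorem}

The next three lemmas, proved in \S\ref{S:branch}, handle the simple branch points, the other branch points, and the main term. Let $N^{\simp}(r;S,L)$ count those covers in $N(r+c(L);S,L)$ whose branch points outside $S$ are all simple.

\begin{lemma}\label{L:simple}
There is an $\eta\in(0,\frac12]$, depending only on $n$, such that if $S\neq\emptyset$, $r\geq0$ and $r+c(L)$ is even, then
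\[
\left|\#\Aut L\cdot N^{\simp}(r;S,L)-\#\Conf_r(E\setminus S)(\F_q)\right|\leq A^{r+h+\deg S}q^{A+(1-\eta)r}.
\]
\end{lemma}

\begin{lemma}\label{L:nonsimple}
Let $t\geq 0$. The sum of $1/\#\Aut L'$, over all pairs $(T,L')$ with $c(L')=t$ and $c(L'_v)\geq2$ for every $v\in T$, is at most $A^{t+h+1}q^{t/2}$.
\end{lemma}

\begin{lemma}\label{L:euler}
We have $A^{-h-1}\leq\kappa_n(E)\leq A^{h+1}$. For $k\geq0$, the coefficient of $u^k$ in $\prod_{v\notin S}M_v(u)$ is
\[
\kappa_n(E)\,q^k\prod_{v\in S}M_v(1/q)^{-1}+O\left(A^{h+\deg S}q^{2k/3}\right).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T:local} from Lemmas~\ref{L:simple}--\ref{L:euler}]
The curve $E$ has a divisor of degree one, so by Riemann--Roch it has a place of degree at most $h+1$. By summing over the algebras at such a place, we may assume that $S\neq\emptyset$. If $b<c(L)$, the left side is zero and the main term is at most $A^{h+1}q^{b-c(L)}$, which is within the error. So assume that $b\geq c(L)$.

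Sort the covers by the set $T$ of places outside $S$ with non-simple branching, and by their completions $L'$ at $T$. Then
\[
N(b;S,L)=\sum_{T,L'}N^{\simp}\bigl(r;S\cup T,(L,L')\bigr),\qquad r=b-c(L)-c(L')\geq0.
\]
Apply Lemma~\ref{L:simple} to each term. The points of $\Conf_r(E\setminus(S\cup T))$ are the reduced divisors of degree $r$ that avoid $S\cup T$. Since $p(n,n)=p(n,n-1)=1$, equation \eqref{E:mass} shows that the main terms add up to $1/\#\Aut L$ times the coefficient of $u^{b-c(L)}$ in $\prod_{v\notin S}M_v(u)$. By Lemma~\ref{L:euler}, this is the stated main term, up to an acceptable error.

Put $t=c(L')$, so that $\deg T\leq t$. By Lemma~\ref{L:nonsimple}, the errors from Lemma~\ref{L:simple} add up to at most
\[
\sum_{t=0}^bA^{t+h+1}q^{t/2}\cdot A^{b+h+\deg S}q^{A+(1-\eta)(b-t)}
\leq(b+1)A^{2b+2h+\deg S+1}q^{A+(1-\eta)b},
\]
where we used $\eta\leq\frac12$. If $q^{\eta/2}\geq2A^2$, the theorem follows with $\delta=\eta/2$ after enlarging $A$.
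\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:wood} from Theorem~\ref{T:local}]
Take $S=E(\F_q)$ and divide by the case $S=\emptyset$. The completions at the points of $S$ are then asymptotically independent, with laws $\mu_v$. The rational points of $C$ over $v$ correspond to the factors of $L_v$ with residue field $\F_q$. The mean of $X_n$ is computed in Example~\ref{E:law}.
\end{proof}

\section{Applications}\label{S:examples}

\begin{example}[The law of $X_n$]\label{E:law}
A tame field extension of $\F_q((t))$ with ramification index $e$ and residue degree $f$ has $c=f(e-1)$, and the sum of $1/\#\Aut$ over these fields is $1/f$. By the exponential formula, the expected value of $y^{X_n}$ is $m_n^{-1}$ times the coefficient of $u^n$ in
\begin{equation}\label{E:gf}
\exp\Bigl((y-1)\sum_{e\geq1}q^{1-e}u^e\Bigr)\prod_{e\geq1}\frac1{1-q^{1-e}u^e}.
\end{equation}
The product equals $\sum_j m_ju^j$. Differentiating at $y=1$ gives the mean in Theorem~\ref{T:wood}.

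Give a partition of $n$ with $j$ parts the weight $q^{j-n}$. The partitions having a part equal to $e$ have total weight $q^{1-e}m_{n-e}$. So the mean is the weighted average number of distinct part sizes, which is Wood's formula. The first values are as follows.
\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{|c|c|}\hline
$n$ & Average number of points in a fiber\\\hline
$3$ & $1+\frac{q}{q^2+q+1}$\\\hline
$4$ & $1+\frac{q^2+q}{q^3+q^2+2q+1}$\\\hline
$5$ & $1+\frac{q^3+2q^2+2q}{q^4+q^3+2q^2+2q+1}$\\\hline
$6$ & $1+\frac{q^4+2q^3+3q^2+2q}{q^5+q^4+2q^3+3q^2+3q+1}$\\\hline
\end{tabular}
\end{center}
\end{example}

\begin{example}[Large degree]
Formula \eqref{E:gf} defines a law for all $n$ and $q$. It is $(1-u)^{-1}$ times a function holomorphic in $|u|<q^{1/2}$. Hence, as $n\to\infty$, the law of $X_n$ tends to the Poisson law of mean $q/(q-1)$. A sum of $q+1$ copies tends to the Poisson law of mean $\lambda(1+q^{-1})$, where $\lambda=q+1+\frac1{q-1}$.

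For a random curve of large genus, \cite{AEKWZ} conjectures the Poisson law of mean $\lambda$. Our limit is exactly that law reweighted by $(1+q^{-1})^{\#C(\F_q)}$. Here is a heuristic reason. The number of maps of very large degree from a given $C$ to $\P^1$ is asymptotically proportional to $\#\Pic^0(C)/\zeta_C(2)$, and each rational point contributes $1+q^{-1}$ to this Euler product. We do not prove the conjecture of \cite{AEKWZ}, since our theorems do not allow $n\to\infty$ with $q$ fixed.
\end{example}

\section{Lemmas}\label{S:lemmas}

This section is purely topological. Let $\mathfrak c$ be the set of transpositions in $S_n$, and let $N=\#\mathfrak c$. Let $\Sigma$ be a compact connected oriented surface with nonempty boundary, let $G\subseteq S_n$ be a subgroup, and let $\cB$ be a principal $G$-bundle on $\partial\Sigma$.

Let $Y^G_r(\Sigma,\cB)$ be the finite covering space of $\Conf_r(\Sigma)$ whose points consist of
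\begin{itemize}
\item a set $B$ of $r$ interior points of $\Sigma$,
\item a principal $G$-bundle on $\Sigma\setminus B$ with local monodromies in $\mathfrak c\cap G$, and
\item an isomorphism of its restriction to $\partial\Sigma$ with $\cB$,
\end{itemize}
up to isomorphism. We call these points covers. Fix a base interval in $\partial\Sigma$ and a trivialization of $\cB$ over it, so that each cover has a monodromy group contained in $G$. Let $Y_r^{G,\full}$ be the locus where this group equals $G$. Call $r$ \emph{admissible} if $(-1)^r$ is the product of the signs of the monodromies of $\cB$.

\begin{theorem}\label{T:top}
There are $I\geq1$ and $J\geq0$, depending only on $n$, such that for every $\Sigma$ and $\cB$, and every admissible $r>Ii+J$, the map
\[
H_i\bigl(Y_r^{S_n,\full}(\Sigma,\cB)\bigr)\longrightarrow H_i(\Conf_r(\Sigma))
\]
is an isomorphism.
\end{theorem}

For a disc $\Delta$, the monodromy group is always generated by transpositions. We use the following cases of \cite[Theorems 1.4.1 and 1.4.2]{LL1}.

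\begin{theorem}[Landesman--Levy]\label{T:LL}
There are $I_0,J_0$, depending only on $n$, with the following properties. Let $P\subseteq S_n$ be generated by transpositions, and let $\mathfrak c_1,\dots,\mathfrak c_s$ be the $P$-conjugacy classes in $\mathfrak c\cap P$. Consider the space of covers of $\Delta$ with monodromy group $P$, arbitrary boundary monodromy, and $r_a$ branch points in the class $\mathfrak c_a$ for each $a$.
\begin{enumerate}
\item If $r_a>I_0i+J_0$, then adding a branch point with any given monodromy in $\mathfrak c_a$ induces an isomorphism on $H_i$.
\item If $P=S_n$ and $r>I_0i+J_0$, then the map from each connected component to $\Conf_r(\Delta)$ induces an isomorphism on $H_i$.
\end{enumerate}
\end{theorem}

We also use the classical fact that $Y_r^{S_n,\full}(\Delta,\cB)$ is nonempty and connected for all large admissible $r$ \cite{Klu}.

\subsection{Adding pairs of branch points}
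The scheme of inverting some stabilization operators and taking cones on the others comes from \cite{LL1}.

Choose disjoint half-discs along the base interval, one for each $\tau\in\mathfrak c$. For $\tau\in G$, let $U_\tau$ push the boundary inward within the corresponding half-disc, and place two branch points with monodromy $\tau$ in the vacated region. This does not change $\cB$, and these maps commute strictly. Put $U_\tau=0$ for $\tau\notin G$. The singular chains
\[
C(\Sigma,\cB)=\bigoplus_rC_*\bigl(Y_r^G(\Sigma,\cB)\bigr)
\]
then form a complex of modules over $\Q[U_\tau:\tau\in\mathfrak c]$. We call $r$ the \emph{rank}.

The operator $U_\tau$ adjoins $\tau$ to the monodromy group. So an upward closed family of monodromy groups defines a subcomplex. An example is the subcomplex $C^{\full}$ of chains on the spaces $Y_r^{G,\full}$. The covers with monodromy group exactly $P$ define a subquotient $C[P]$, on which $U_\tau=0$ for $\tau\notin P$.

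For disjoint sets $\Theta,\Xi\subseteq\mathfrak c$, let $H_{\Theta,\Xi}(C)$ be the homology of the Koszul complex on the $U_\sigma$ with $\sigma\in\Xi$, with coefficients in $C[U_\tau^{-1}:\tau\in\Theta]$. Each Koszul generator has degree $1$ and rank $2$. Write $H_\Theta=H_{\Theta,\mathfrak c\setminus\Theta}$. These functors take short exact sequences to long exact sequences. On $H_\Theta$, the operator $U_\tau$ is invertible if $\tau\in\Theta$ and zero otherwise.

\begin{lemma}\label{L:disc}
Let $\Sigma=\Delta$.
\begin{enumerate}
\item There are $I_1\geq1$ and $J_1$, depending only on $n$, such that $H_\emptyset(C[P])$ vanishes in degree $i$ and rank $r>I_1i+J_1$.
\item If $P$ does not normalize $\Theta$, then $H_\Theta(C[P])=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), refine the rank to the multigrading $(r_0,r_1,\dots,r_s)$, where $r_0\leq2N$ is the contribution of the Koszul generators outside $P$. In total rank $r>2N$, some $r_a$ with $a\geq1$ is at least $(r-2N)/n$. Choose $\tau\in\mathfrak c_a$. By Theorem~\ref{T:LL}(1), the cone of $U_\tau$ has no homology in degrees at most $i$ when its $a$-th rank exceeds $I_0i+J_0+2$. The Koszul complex is filtered by copies of this cone, shifted up in degree and shifted by at most $2N$ in rank. This proves (1).

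For (2), if $\Theta\not\subseteq P$ then we are inverting a zero operator. Otherwise some $\mathfrak c_a$ contains both a $\tau\in\Theta$ and a $\sigma\notin\Theta$. After we invert $U_\tau$, the operator $U_\sigma$ is an isomorphism on homology, by Theorem~\ref{T:LL}(1). So the Koszul complex is acyclic.
\end{proof}

\subsection{Cutting the surface}
Choose $m=1-\chi(\Sigma)$ disjoint oriented arcs that cut $\Sigma$ into a disc $\Delta$ and avoid the base interval and the half-discs. Trivialize $\cB$ at their endpoints. Similar decompositions are used in \cite{EL,LL2}.

Suppose that a cover has $j$ branch points on one of the arcs. For $0\leq i\leq j$, let $g_i\in G$ be the holonomy along the arc, passing to the right of the first $i$ points and to the left of the others. Put
\[
x_i=g_{i-1}^{-1}g_i\in\mathfrak c\cap G,\qquad y_i=x_1\cdots x_{i-1}\,x_i\,x_{i-1}\cdots x_1.
\]
Then $x_i$ and $y_i$ are the monodromies around the $i$-th point, reached from the start of the arc along its right and left sides respectively.

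A \emph{state} $s$ is a choice of such a sequence $(g_0,\dots,g_j)$ for each arc. It determines a bundle $\cB_s$ on $\partial\Delta$, which agrees with $\cB$ along $\partial\Sigma$ and has holonomies $g_0$ and $g_j$ along the left and right sides of each arc. Once the positions of the branch points on the arcs are fixed, a cover of $\Sigma$ is the same as a state $s$ together with a cover of $(\Delta,\cB_s)$.

For a given arc and $y\in\mathfrak c\cap G$, let $\ell_y$ add a branch point to $\Delta$ from the left side of the arc, with monodromy $y$ as measured from the start. This replaces $g_0$ by $g_0y$. Define $\rho_y$ on the right side in the same way; it replaces $g_j$ by $g_jy$. These maps commute with the $U_\tau$. On $H_{\Theta,\Xi}$ they satisfy
\begin{equation}\label{E:relations}
\ell_x\rho_y=\rho_y\ell_x,\qquad\ell_x\ell_y=\ell_{xyx}\ell_x,\qquad\rho_x\rho_y=\rho_{xyx}\rho_x.
\end{equation}
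Indeed, each relation compares the two orders of inserting the same two points, and the homotopies are supported away from the half-discs.

\begin{lemma}\label{L:cut}
Let $C'\subseteq C(\Sigma,\cB)$ be defined by an upward closed family of monodromy groups. Let $C'_s\subseteq C(\Delta,\cB_s)$ be given by the covers of $\Delta$ that glue with $s$ to a cover in $C'$. There is a spectral sequence converging to $H_{\Theta,\Xi}(C')$ with
\[
E^1=\bigoplus_sH_{\Theta,\Xi}(C'_s),
\]
where each summand is shifted in degree and rank by the number of points of $s$. The differential $d^1$ is the sum over the arcs, with the usual signs, of the maps
\begin{align}\label{E:d}
(x_1,\dots,x_j)\otimes z\longmapsto\sum_{i=1}^j(-1)^{i-1}\Bigl[&(x_1,\dots,x_{i-1},x_{i+1},\dots,x_j)\otimes\ell_{y_i}z\\
&-(x_1,\dots,x_{i-1},x_ix_{i+1}x_i,\dots,x_ix_jx_i)\otimes\rho_{x_i}z\Bigr].\notag
\end{align}
\end{lemma}

\begin{proof}
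Filter by the open sets on which at most $j$ branch points lie on the arcs. The locus with exactly $j$ such points is a submanifold of codimension $j$, co-oriented by the orientations of $\Sigma$ and of the arcs. Up to contractible factors, it is the disjoint union over states of the spaces of covers of $\Delta$.

The Thom isomorphism is the product with a small cube that moves the $j$ points across their arcs. It commutes with the $U_\tau$, so it identifies the graded pieces, as complexes of modules, up to quasi-isomorphism. The faces of the cube give $d^1$. If the $i$-th point leaves to the left, the remaining $x_k$ are unchanged. If it leaves to the right, the remaining $y_k$ are unchanged, which replaces $x_k$ by $x_ix_kx_i$ for $k>i$. The $j$-th graded piece lies in degrees at least $j$, so the spectral sequence converges.
\end{proof}

The space $\Conf_r(\Delta)$ has a cell model with at most $2^r$ cells, and $Y_r^G(\Delta,\cB_s)$ covers it with degree at most $N^r$. There are at most $2^{r+m}(n!)^mN^j$ states with $j\leq r$ points, where the factor $2^{r+m}$ already accounts for all distributions of at most $r$ points among the arcs. Taking $\Theta=\Xi=\emptyset$, we obtain
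\begin{equation}\label{E:betti}
\dim H_*\bigl(Y_r^G(\Sigma,\cB)\bigr)\leq(4N)^r(2\cdot n!)^m.
\end{equation}
The same argument gives this bound for $\Conf_r(\Sigma)$.

\subsection{Inverting some of the operators}

\begin{lemma}\label{L:normalize}
Let $\Theta\subseteq\mathfrak c\cap G$, and let $C'\subseteq C(\Sigma,\cB)$ be given by the covers whose monodromy group does not normalize $\Theta$. Then $H_\Theta(C')=0$.
\end{lemma}

\begin{proof}
We show that $E^2=0$ in Lemma~\ref{L:cut}. By Lemma~\ref{L:disc}(2), a state $s$ contributes only if the monodromy of $\cB_s$ normalizes $\Theta$. In that case we can transport $\Theta$ unambiguously around $\partial\Delta$. At the start of each arc we obtain two sets of transpositions, $\Theta^\ell$ on the left and $\Theta^\rho$ on the right.

We first record two facts about the operators on $H_\Theta(C(\Delta,\cB_s))$. They are stated for $\ell$, and they hold equally for $\rho$.
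\begin{itemize}
\item[(a)] If $y$ does not normalize $\Theta^\ell$, then $\ell_y=0$. This is because $\ell_y$ factors through the covers whose monodromy does not normalize $\Theta$, and Lemma~\ref{L:disc}(2) applies to these.
\item[(b)] The operator $\ell_y^2$ is invertible if $y\in\Theta^\ell$, and nilpotent otherwise. To see this, slide the inserted pair along $\partial\Delta$ to the base interval. This shows that $\ell_y^2=U_\tau$ on ordinary homology, where $\tau$ is the transport of $y$. The difference $\ell_y^2-U_\tau$ commutes with every $U_\sigma$. The Koszul complex has a finite filtration whose quotients are sums of shifts of the localized chain complex, so this difference is nilpotent on $H_\Theta$.
\end{itemize}
By (a), the nonzero terms of $d^1$ preserve the sets $\Theta^\ell$ and $\Theta^\rho$ on all arcs. We may therefore regard these sets as fixed.

Call an arc \emph{pure} if $\Theta^\ell=\Theta^\rho$ and every $x_i$ normalizes this set. If a cover of $\Delta$ has monodromy normalizing $\Theta$, then the glued cover of $\Sigma$ has that property exactly when all arcs are pure. So a state with only pure arcs contributes zero, by Lemma~\ref{L:disc}(2). Every other state contributes the whole of $H_\Theta(C(\Delta,\cB_s))$.

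In such a state, consider the first impure arc. On it, put $k=0$ if $\Theta^\ell\neq\Theta^\rho$. Otherwise let $k$ be the least index such that $x_k$ does not normalize $\Theta^\ell$. Call $x_1,\dots,x_k$ the \emph{head} of the arc, and call the remaining word its \emph{tail}. If $k\geq1$, both terms with $i=k$ in \eqref{E:d} vanish by (a), and the nonzero terms with $i<k$ lower $k$ by one. Pure arcs stay pure. Hence the first impure arc is preserved by $d^1$.

Filter $E^1$ by $k$ plus the number of points on the other arcs. In the associated graded complex, the head and the states of the other arcs are fixed. Up to sign, the differential $d$ is \eqref{E:d} applied to the tail, with $\ell_y$ replaced by $\ell'_y=\ell_{uyu^{-1}}$, where $u=x_1\cdots x_k$. The operators $\ell'$ and $\rho$ again satisfy \eqref{E:relations}.

By the choice of $k$, the sets $u^{-1}\Theta^\ell u$ and $\Theta^\rho$ are different. They have the same size, so we may pick $\tau$ in the first and not in the second. For a tail $w$, define
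\[
\mathsf h(w\otimes z)=(\tau,w)\otimes\ell'_\tau z+(\tau,\tau w\tau)\otimes\rho_\tau z,
\]
where $\tau w\tau$ is conjugated letter by letter. In $d\mathsf h(w\otimes z)$, the terms that remove the new first letter are
\[
w\otimes(\ell'_\tau)^2z-\tau w\tau\otimes\rho_\tau\ell'_\tau z+\tau w\tau\otimes\ell'_\tau\rho_\tau z-w\otimes\rho_\tau^2z.
\]
By \eqref{E:relations}, the middle two cancel, and the terms that remove other letters add up to $-\mathsf hd(w\otimes z)$. Therefore
\[
d\mathsf h+\mathsf hd=(\ell'_\tau)^2-\rho_\tau^2.
\]
By (b), an automorphism of the graded complex is thus homotopic to a nilpotent map. So the graded complex is acyclic, and $E^2=0$.
\end{proof}

\begin{lemma}\label{L:support}
If $G$ does not normalize $\Theta$, then $H_\Theta(C^{\full}(\Sigma,\cB))=0$.
\end{lemma}

\begin{proof}
If $\Theta\not\subseteq G$, we are inverting a zero operator. Otherwise we induct on $\#G$. The complex $C'$ of Lemma~\ref{L:normalize} contains $C^{\full}$. The quotient is filtered by the complexes $C[G']$, where $G'\subsetneq G$ does not normalize $\Theta$. Each $C[G']$ is a direct sum of complexes $C^{\full}$ for the group $G'$, indexed by reductions of $\cB$ to $G'$. These have $H_\Theta=0$ by induction, and $C'$ has $H_\Theta=0$ by Lemma~\ref{L:normalize}.
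\end{proof}

\subsection{Inverting all of the operators}
From now on $G=S_n$. The operators $U_\tau$ and Lemma~\ref{L:cut} also make sense for $\overline C(\Sigma)=\bigoplus_rC_*(\Conf_r(\Sigma))$, by forgetting the covers. The algebraic step below is a form of the averaging argument of Etingof and Gra\~na \cite{EG}.

\begin{lemma}\label{L:stable}
The map $H_{\mathfrak c}(C^{\full}(\Sigma,\cB))\to H_{\mathfrak c}(\overline C(\Sigma))$ is an isomorphism in every admissible rank.
\end{lemma}

\begin{proof}
A proper subgroup of $S_n$ omits a transposition, so $C^{\full}$ and $C$ have the same localization, on any surface. Let $Q$ be the stable homology of the spaces $\Conf_r(\Delta)$. By Theorem~\ref{T:LL}(2) and connectedness, $H_{\mathfrak c}(C(\Delta,\cB_s))$ is identified with $Q$ in each rank that is admissible for $\cB_s$. Under this identification, every $\ell_y$ and $\rho_y$ is the identity.

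If $r$ is admissible for $\cB$ and $s$ has $j$ points, then $r-j$ is admissible for $\cB_s$. So in rank $r$, the map on $E^1$ pages is
\[
\cT^{\otimes m}\otimes Q\longrightarrow\Q[v]^{\otimes m}\otimes Q.
\]
Here $\cT$ is the complex spanned by the states of one arc, and $\Q[v]$ has $v$ in degree one and zero differential. A state with $j$ points maps to $v^j$. It suffices to show that $\cT\to\Q[v]$ is a quasi-isomorphism.

Let $V$ have basis $v_x$ for $x\in\mathfrak c$. Write a state as $v_{x_1}\cdots v_{x_j}g_j^{-1}$. By \eqref{E:d}, this identifies $\cT$ with the differential graded algebra generated by $\Q[S_n]$ and $V$, subject to
\[
\gamma v_x=v_{\gamma x\gamma^{-1}}\gamma\quad(\gamma\in S_n),\qquad dv_x=1-x.
\]
Let $e\in\Q[S_n]$ be the averaging idempotent. Transpositions generate $S_n$, so $1-e$ is a boundary. Hence $S_n$ acts trivially on $H_*(\cT)$ by left multiplication, and $H_*(\cT)=H_*(e\cT)$.

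In positive degrees, $e\cT=(V\otimes\cT)^{S_n}$. For an invariant element $\sum v_xt_x$, we have
\[
d\sum v_xt_x=\sum(1-x)t_x-\sum v_x\,dt_x.
\]
The first sum is invariant and is killed by $e$, so it is zero. It follows that $H_0(\cT)=\Q$ and
\[
H_j(\cT)=(V\otimes H_{j-1}(\cT))^{S_n}=V^{S_n}\otimes H_{j-1}(\cT).
\]
Thus each $H_j(\cT)$ has dimension one. Finally, $(\sum_xv_x)^je$ is a cycle, and it maps to $N^jv^j\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:top}]
Write $C=C^{\full}(\Sigma,\cB)$. Each $C_s$ in Lemma~\ref{L:cut} is filtered by complexes $C[P]$ on the disc. Since $I_1\geq1$, shifting degree and rank by the same amount preserves the bound of Lemma~\ref{L:disc}(1). Hence $H_{\emptyset,\mathfrak c}(C)$ vanishes in degree $i$ and rank $r>I_1i+J_1$, whatever $\Sigma$ and $\cB$ are.

Next, $H_{\Theta,\Xi}(C)=0$ whenever $\Theta$ and $\Xi$ are both nonempty. If $\Theta\cup\Xi=\mathfrak c$, this is Lemma~\ref{L:support}, because $\mathfrak c$ is a single conjugacy class. In general we use descending induction on $\#(\Theta\cup\Xi)$. For $\sigma$ in neither set, the vanishing for $(\Theta,\Xi\cup\{\sigma\})$ says that $U_\sigma$ is invertible on $H_{\Theta,\Xi}(C)$. The vanishing for $(\Theta\cup\{\sigma\},\Xi)$ says that it is locally nilpotent there. So the group is zero.

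Now let $\Xi\neq\emptyset$ and $\sigma\notin\Xi$. Suppose that $H_{\emptyset,\Xi\cup\{\sigma\}}(C)$ vanishes for $r>I_1i+J'$. By the long exact sequence of a cone, $U_\sigma$ is injective on $H_{\emptyset,\Xi}(C)$ for $r>I_1(i+1)+J'$. It is locally nilpotent, by the previous paragraph. So $H_{\emptyset,\Xi}(C)$ vanishes in this range. After $N-1$ such steps, we find that the cone of each single $U_\tau$ has no homology for $r>I_1i+J_1+(N-1)I_1$.

Thus, for suitable $I$ and $J$, every $U_\tau$ is an isomorphism on $H_i(C)$ in ranks $r>Ii+J$. In this range $H_i(Y_r^{S_n,\full})$ equals its localization. By Lemma~\ref{L:stable}, it therefore injects into $H_i(\Conf_r(\Sigma))$ for admissible $r$. The case $i=0$ of that lemma shows that $Y_r^{S_n,\full}$ is nonempty. It is a finite covering of a connected space, so the transfer shows that the map is also surjective.
\end{proof}

\section{Simple and non-simple branch points}\label{S:branch}

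\subsection{Simple branch points}

\begin{proof}[Proof of Lemma~\ref{L:simple}]
Let $R=W(\F_q)$. Lift $E$ to a smooth proper curve $\mathcal E$ over $R$, and lift $S$ to a divisor $\mathcal S$ that is \'etale over $R$. Form the root stack of $\mathcal E$ of index $n!$ along $\mathcal S$, and let $\mathcal G$ be its reduced gerbe over $\mathcal S$. Since $n!$ is invertible in $R$, tuples $L$ are equivalent to degree $n$ finite \'etale covers of the special fiber of $\mathcal G$. Such covers lift uniquely to $\mathcal G$. Let $\mathcal L$ be the lift of our $L$.

Put $\mathcal Z=\Conf_r(\mathcal E\setminus\mathcal S)$. Over a point $B$ of $\mathcal Z$, consider the full covers that are simply branched along $B$ and unramified outside $B\cup\mathcal S$. By Grothendieck's theory of tame covers, these form a stack that is proper and \'etale over $\mathcal Z$, because the order of $S_n$ is invertible \cite[XIII]{SGA1}; see also \cite{EL}. Now add the datum of an isomorphism with $\mathcal L$ over $\mathcal G$. This is a finite \'etale condition, and it removes all automorphisms because $S\neq\emptyset$. We obtain a finite \'etale $\mathcal Z$-scheme $\mathcal Y$. A cover with the required completions has $\#\Aut L$ such isomorphisms, so
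\[
\#\mathcal Y(\F_q)=\#\Aut L\cdot N^{\simp}(r;S,L).
\]

Embed $R$ in $\C$. Let $\Sigma$ be $\mathcal E(\C)$ with small discs around $\mathcal S(\C)$ removed, so that $m=2h+\deg S-1$. The cover $\mathcal L$ gives a bundle $\cB$ on $\partial\Sigma$. Up to homotopy, $\mathcal Y(\C)\to\mathcal Z(\C)$ is the covering $Y_r^{S_n,\full}(\Sigma,\cB)\to\Conf_r(\Sigma)$. The rank $r$ is admissible because $r+c(L)$ is even.

After an unramified extension of $R$, the ordered configuration space is the complement of a relative normal crossings divisor in a smooth proper $R$-scheme. One obtains this scheme from $\mathcal E^r$ by successively blowing up the loci where points collide or meet $\mathcal S$; compare \cite[Appendix B]{EL}. By \cite[Proposition 7.7]{EVW}, any finite \'etale cover of such a complement has the same $\ell$-adic cohomology on its two geometric fibers, compatibly with finite group actions. Taking $S_r$-invariants, we see that $\mathcal Y$ and $\mathcal Z$ have the same Betti numbers over $\overline\F_q$ as over $\C$.

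Both varieties are smooth of dimension $r$. By Theorem~\ref{T:top} and Poincar\'e duality, their groups $H^k_c$ over $\overline\F_q$ have equal dimensions for $k>2r-(r-J)/I$. In these degrees $\mathcal Y\to\mathcal Z$ is surjective, so pullback is injective, and hence is a Frobenius-equivariant isomorphism. These degrees therefore cancel when we subtract the two trace formulas. In every other degree, Deligne's theorem bounds the Frobenius eigenvalues by $q^{r-(r-J)/2I}$, and \eqref{E:betti} bounds their number. The lemma follows with $\eta=1/(2I)$.
\end{proof}

\subsection{Non-simple branch points}

\begin{proof}[Proof of Lemma~\ref{L:nonsimple}]
We have $\deg T\leq t/2$, so there are at most $4^{h+1}q^{t/2}$ choices of $T$. By \eqref{E:mass}, the algebras at each place have total weight at most $n!$.
\end{proof}

\subsection{The main term}

\begin{proof}[Proof of Lemma~\ref{L:euler}]
Write $\prod_{v\notin S}M_v(u)=Z_E(u)F(u)$, where $Z_E$ is the zeta function and
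\[
F(u)=\prod_{v\in S}(1-u^{\deg v})\prod_{v\notin S}(1-u^{\deg v})M_v(u).
\]
For $|u|\leq q^{-2/3}$, each factor in the second product differs from $1$ by at most $A|v|^{-4/3}$. The Weil bound gives $\sum_v|v|^{-4/3}\leq A(h+1)$. So $F$ is holomorphic on this disc, and it is bounded there by $A^{h+\deg S+1}$ after enlarging $A$. On the boundary circle, $|Z_E(u)|\leq A^{h+1}$.

The only pole of $Z_E$ in the disc is at $u=1/q$, where
\[
\lim_{u\to1/q}(1-qu)Z_E(u)=\frac{q^{1-h}\,\#\Pic^0(E)}{q-1}.
\]
Cauchy's formula now gives the coefficient. This limit lies between $(1-q^{-1/2})^{2h}$ and $2\cdot4^h$. Together with
\[
1-|v|^{-2}\leq(1-|v|^{-1})M_v(1/q)\leq1+A|v|^{-2},
\]
this gives the bounds on $\kappa_n(E)$.
\end{proof}

\section{Further applications}\label{S:further}

We take $A$, $q_0$ and $\delta$ to be valid in Theorem~\ref{T:local} for all degrees $2\leq m\leq n$.

\subsection{Arbitrary monodromy}
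Call a factorization $C\to D\to E$ a \emph{tower} if $C\to D$ is full of some degree $m\geq2$. Counting through an intermediate field is a familiar device; see \cite{CDO} for quartic number fields.

\begin{lemma}\label{L:tower}
\begin{enumerate}
\item The number of covers of $E$ of degree at most $n$ with at most $d$ geometric branch points is at most $A^{d+h+1}q^d$.
\item A cover with a simple branch point factors as a tower in exactly one way.
\end{enumerate}
\end{lemma}

\begin{proof}
There are at most $4^{h+1}q^d$ possible branch loci. The tame arithmetic fundamental group of the complement of one of them is topologically generated by $2h+d+1$ elements. This proves (1).

For (2), the transpositions in the geometric monodromy group generate a product of symmetric groups. Its orbits are blocks of a common size $m\geq2$, and the arithmetic monodromy group permutes them. They define a tower over $\F_q$. In any other tower, a transposition must interchange two sheets in the same block, since the blocks have size at least two. So our blocks refine those of the other tower. As the full symmetric group is primitive, the two systems of blocks coincide.
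\end{proof}

\begin{theorem}\label{T:all}
Let $q\geq q_0(n)$ and fix $E$. For even $b$, the number of degree $n$ covers of $E$ with $b(C/E)=b$ is $\lambda_n(E)q^b+O_E(q^{(1-\delta)b})$, where
\[
\lambda_n(E)=\sum_{\substack{m\mid n\\m\geq2}}\ \sum_{\substack{D\to E\\\text{of degree }n/m}}\frac{\kappa_m(D)\,q^{-m\,b(D/E)}}{\#\Aut(D/E)}.
\]
The numbers of points in the fibers over $E(\F_q)$ have the following joint limiting distribution. Choose $(m,D)$ with probability proportional to its term in this convergent sum, and then place independent copies of $X_m$ over the points of $D(\F_q)$. The same holds for the towers with a fixed $m$.
\end{theorem}

\begin{proof}
A cover with no simple branch point has at most $b/2$ branch points. By Lemma~\ref{L:tower}(1), such covers number $O_E(A^bq^{b/2})$, which is negligible for large $q$. Each has a bounded number of factorizations. By Lemma~\ref{L:tower}(2), we may therefore count towers.

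In a tower, $b(C/D)=b-m\,b_D$, where $b_D=b(D/E)$. Apply Theorem~\ref{T:local} over $D$ with $S=D(\F_q)$, a set of size at most $n\,\#E(\F_q)$. We have $g_D\leq nh+b_D$, and there are $O_E(A^{b_D}q^{b_D})$ curves $D$ with a given $b_D$. Since $m\geq2$ and $\delta\leq\frac14$, the total error is
\[
O_E\Bigl(\sum_{b_D\geq0}A^{2b_D}q^{b_D}q^{(1-\delta)(b-2b_D)}\Bigr)
=O_E\Bigl(q^{(1-\delta)b}\sum_{b_D\geq0}A^{2b_D}q^{-b_D/2}\Bigr).
\]
The last sum converges for $q>A^4$. The same estimate, with $\kappa_m(D)\leq A^{g_D+1}$, shows that the main terms converge.
\end{proof}

\begin{example}[Dihedral tetragonal curves]\label{E:D4}
Take $E=\P^1$, $n=4$ and $m=2$. Apart from a negligible set, these towers are the covers with geometric monodromy $D_4$. So their point counts are distributed as follows. Choose a double cover $D\to\P^1$ with probability proportional to $\kappa_2(D)q^{-4g_D}$, and add up $\#D(\F_q)$ independent copies of $X_2$.

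Write $1+\chi(z)$ for the number of rational points of $D$ over $z\in\P^1(\F_q)$. Since $X_2$ has mean $1$, the covariance of the fibers over $z\neq z'$ equals the covariance of $\chi(z)$ and $\chi(z')$.

The curves $D$ of genus $k\geq1$ have total probability at most $A^{k+1}q^{-2k}$, and they satisfy $|\sum_z\chi(z)|\leq2k\sqrt q$. In genus zero, $\sum_z\chi(z)=0$ and $\sum_z\chi(z)^2=q\pm1$. The law of $D$ is invariant under $\operatorname{PGL}_2(\F_q)$. So the mean of $\chi(z)\chi(z')$ is the mean of
\[
\frac{(\sum_w\chi(w))^2-\sum_w\chi(w)^2}{q(q+1)},
\]
and the mean of $\chi(z)$ is $O(q^{-5/2})$. The covariance is therefore $-q^{-1}+O(q^{-2})$, with an absolute implied constant. For large $q$, the fibers are negatively correlated.
\end{example}

\subsection{Curves of fixed gonality}\label{S:gonality}
For $m\mid n$ with $m\geq2$, and a curve $D$ of gonality $n/m$, put
\[
\omega(m,D)=\frac{\kappa_m(D)\,q^{-2-m(2g_D-2)}}{\#\Aut D}.
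\]
We will prove Theorem~\ref{T:gonality} with $\gamma_n=\sum\omega(m,D)$. The limiting distribution is obtained by choosing $(m,D)$ with probability $\omega(m,D)/\gamma_n$ and adding up $\#D(\F_q)$ independent copies of $X_m$. For prime $n$, the only pair is $(n,\P^1)$. For instance, $\gamma_2=q^{-1}$ and $\gamma_3=q+1+q^{-1}$.

\begin{proof}[Proof of Theorem~\ref{T:gonality}]
Let $\theta=1/(3n)$ and assume that $g>3n^2$. For $C$ of genus $g$, call a cover $C\to D$ \emph{standard} if it is full of degree $2\leq m\leq n$ and $g_D\leq\theta g$.

Suppose that $C\to D$ is standard, and that $C\to D'$ has degree at most $n$ with $g_{D'}\leq\theta g$. If the two subfields generated $\F_q(C)$, Castelnuovo's inequality \cite[Theorem 3.11.3]{Sti} would give $g\leq2n\theta g+n^2$, which is false. A full cover has no intermediate fields, so $C\to D'$ factors through $D$. Hence a standard cover is unique when it exists, and every automorphism of $C$ descends to $D$. Moreover, $\gon C=n$ if and only if $m\gon D=n$.

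By Lemma~\ref{L:tower}(1), there are $O(A^kq^{2k})$ curves $D$ of genus $k$ and gonality at most $n$. A degree $m$ cover $C\to D$ has
\[
b(C/D)=2g-2-m(2k-2)\leq2g-4k+2n.
\]

We first discard the curves of gonality $n$ that have no standard cover. Choose a degree $n$ map from such a curve to $\P^1$. If it has no simple branch point, it is one of $O(A^gq^g)$ possibilities. Otherwise it factors as a tower with $g_D>\theta g$. By Lemma~\ref{L:tower}(1), the number of these is
\[
O\Bigl(A^g\sum_{k>\theta g}q^{2k}q^{2g-4k}\Bigr)=O\bigl(A^gq^{(2-2\theta)g}\bigr).
\]
Both bounds save a power of $q^g$ when $q$ is large.

By uniqueness of the standard cover, the remaining curves have total weight
\[
\sum_m\ \sum_{\substack{\gon D=n/m\\g_D\leq\theta g}}\frac{1}{\#\Aut D}\cdot
\#\{\text{full covers }C\to D\text{ of degree }m\text{ and genus }g\},
\]
where the covers carry their usual weights. Apply Theorem~\ref{T:local} over $D$ with $S=D(\F_q)$, a set of size at most $n(q+1)$. For each choice of local algebras, the main term is $\omega(m,D)q^{2g}\prod_{v\in S}\mu_v(L_v)$. Since $\delta\leq\frac14$, the errors add up to
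\[
O\Bigl(\sum_{k\geq0}A^{2k}q^{2k}q^{(1-\delta)(2g-4k)}\Bigr)=O\bigl(q^{2(1-\delta)g}\bigr).
\]
Finally, the terms $\omega(m,D)$ with $g_D=k$ add up to $O(A^{2k}q^{-2k})$. So $\gamma_n$ is finite, and restoring the terms with $g_D>\theta g$ costs only an error that saves a power. The pair $(n,\P^1)$ shows that $\gamma_n>0$. Summing over the local algebras that give a prescribed value of $\#C(\F_q)$ yields the stated distribution.
\end{proof}

\begin{thebibliography}{AEKWZ}

\bibitem[AEKWZ]{AEKWZ} J.~Achter, D.~Erman, K.~Kedlaya, M.~M.~Wood and D.~Zureick-Brown, \emph{A heuristic for the distribution of point counts for random curves over a finite field}, Philos. Trans. Roy. Soc. A 373 (2015), 20140310.

\bibitem[Bha]{Bha} M.~Bhargava, \emph{Mass formulae for extensions of local fields, and conjectures on the density of number field discriminants}, Int. Math. Res. Not. (2007), rnm052.

\bibitem[BSW]{BSW} M.~Bhargava, A.~Shankar and X.~Wang, \emph{Geometry-of-numbers methods over global fields I: Prehomogeneous vector spaces}, arXiv:1512.03035.

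\bibitem[CDO]{CDO} H.~Cohen, F.~Diaz y Diaz and M.~Olivier, \emph{Enumerating quartic dihedral extensions of $\Q$}, Compositio Math. 133 (2002), 65--93.

\bibitem[DW]{DW} B.~Datskovsky and D.~Wright, \emph{Density of discriminants of cubic extensions}, J. Reine Angew. Math. 386 (1988), 116--138.

\bibitem[EL]{EL} J.~Ellenberg and A.~Landesman, \emph{Homological stability for generalized Hurwitz spaces and Selmer groups in quadratic twist families over function fields}, arXiv:2310.16286.

\bibitem[EVW]{EVW} J.~Ellenberg, A.~Venkatesh and C.~Westerland, \emph{Homological stability for Hurwitz spaces and the Cohen--Lenstra conjecture over function fields}, Ann. of Math. 183 (2016), 729--786.

\bibitem[EW]{EW} D.~Erman and M.~M.~Wood, \emph{Semiample Bertini theorems over finite fields}, Duke Math. J. 164 (2015), 1--38.

\bibitem[EG]{EG} P.~Etingof and M.~Gra\~na, \emph{On rack cohomology}, J. Pure Appl. Algebra 177 (2003), 49--59.

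\bibitem[Klu]{Klu} P.~Kluitmann, \emph{Hurwitz action and finite quotients of braid groups}, in Braids, Contemp. Math. 78 (1988), 299--325.

\bibitem[KR]{KR} P.~Kurlberg and Z.~Rudnick, \emph{The fluctuations in the number of points on a hyperelliptic curve over a finite field}, J. Number Theory 129 (2009), 580--587.

\bibitem[LL1]{LL1} A.~Landesman and I.~Levy, \emph{Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem[LL2]{LL2} A.~Landesman and I.~Levy, \emph{The stable homology of Hurwitz modules and applications}, arXiv:2510.02068.

\bibitem[Ma]{Ma} Z.~Y.~Ma, \emph{Optimal homological stability: bounding secondary terms of Cohen--Lenstra moments and $S_d$-fields over $\F_q[t]$}, arXiv:2611.23721.

\bibitem[San]{San} T.~Santens, \emph{The leading constant in Malle's conjecture over function fields}, arXiv:2512.12838.

\bibitem[SGA1]{SGA1} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental}, Lecture Notes in Math. 224, Springer, 1971.

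\bibitem[Sti]{Sti} H.~Stichtenoth, \emph{Algebraic Function Fields and Codes}, 2nd ed., Springer, 2009.

\bibitem[Woo]{Wood} M.~M.~Wood, \emph{The distribution of the number of points on trigonal curves over $\F_q$}, Algebra Number Theory 6 (2012); arXiv:1108.2526.

\end{thebibliography}

\end{document}
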